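\documentclass[11pt,reqno]{article}
\usepackage[text={155mm,235mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ntt}{Notations}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm(\arabic*),noitemsep,leftmargin=*}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dq}{\overline Q}
\newcommand{\nq}{\mathbf N(Q)}
\newcommand{\ep}{\varepsilon}
\newcommand{\hm}{\widehat\mu}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
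\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Quantized quiver varieties and the necklace coproduct}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schedler's Hopf algebra of quantized necklaces maps onto the quantum Hamiltonian reduction of every representation space of a quiver. Holland described these reductions when the moment map is flat. In this paper, we describe them for all quivers, dimension vectors and parameters. We show that the necklace coproduct descends to them, and that a reduction is nonzero exactly when its parameter satisfies the Kac--Kazhdan condition. For a quiver without loops, this is the condition for a simple module to occur in a Verma module over the associated Kac--Moody algebra. Every nonzero reduction is a domain and quantizes a normal subvariety of the quiver variety, whose dimension we compute. This decides in all cases whether quantization commutes with reduction.

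\noindent{\bf Keywords:} Necklace Hopf algebra, Quiver variety, Quantum Hamiltonian reduction, Verma module

\noindent{\bf MSC2020:} 16G20, 16S32, 16T05, 17B67
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper determines the quantum Hamiltonian reductions attached to a quiver, with no assumption on the moment map. Let $Q$ be a finite quiver with double $\dq$. Ginzburg \cite{Gin} and Bocklandt and Le Bruyn \cite{BLB} found a Lie bracket on the necklaces of $\dq$, and realized smooth affine quiver varieties as its coadjoint orbits. Schedler \cite{Sch} quantized the necklaces to a Hopf algebra $\nq$, which acts on the representation spaces of $Q$ by invariant differential operators. Chen, Huang, Liu and Zhang \cite{CHLZ} refined it to a biquantization, and proposed to use it to study the quantum geometry of quiver varieties.

The classical geometry is known through the work of Crawley-Boevey \cite{CB1,CB2,CB3}. For every dimension vector, he determined which scalars lie in the image of the moment map, and he described the corresponding quotients in terms of the root system. The quantum reductions are understood under additional hypotheses. Holland \cite{Hol} proved that quantization commutes with reduction when the moment map is flat. For framed quivers, Bezrukavnikov and Losev \cite[\S2]{BL} identified the reduction at a Zariski generic parameter with the global sections of a quantized resolution. The Jordan quiver, whose moment map is in general not flat, is covered by the theorem of Levasseur and Stafford \cite{LS}. Zhao \cite{Zhao} studied the reduction on the level of necklaces, and Liu, Zhang and Zhao \cite{LZZ} did so for the Jordan quiver.

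For an arbitrary dimension vector and parameter, we are not aware of a criterion even for the reduction to be nonzero. We give such a criterion and then identify the algebra. The answer differs from the classical one by a shift, which is produced by the coproduct of $\nq$.

\subsection{Main result}

On $\C^{Q_0}$, with coordinate vectors $\ep_i$, put
\[
(\alpha,\beta)=2\sum_{i\in Q_0}\alpha_i\beta_i-\sum_{e\in\dq}\alpha_{e_s}\beta_{e_t},
\qquad p(\alpha)=1-\tfrac12(\alpha,\alpha).
\]
Fix a finite dimensional space $\mathfrak h\supset\C^{Q_0}$ with a nondegenerate symmetric form extending $(-,-)$. We encode a dimension vector $\alpha$ and a parameter $\lambda\in\C^{Q_0}$ by two weights $\nu,\nu'\in\mathfrak h$:
\begin{equation}\label{eq:weights}
\alpha=\nu-\nu',\qquad \lambda_i=\tfrac12(\nu+\nu',\ep_i).
\end{equation}
Every pair $(\alpha,\lambda)$ arises in this way. Let $W_\alpha$ be the Weyl algebra of the space $\Rep_\alpha$ of representations of $\dq$, let $G_\alpha=\prod_i\GL(\alpha_i)$, and let $\hm$ be the symmetrically ordered quantum moment map. The quantum Hamiltonian reduction is
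\[
A(\nu,\nu')=\bigl(W_\alpha/W_\alpha(\hm-\lambda)\bigr)^{G_\alpha},
\]
with the Bernstein filtration. It is a quotient of $\nq$. We set $A(\nu,\nu')=0$ if $\nu-\nu'$ is not a dimension vector. The classical reduction at the parameter zero, with its reduced structure, is the quiver variety $\M(\alpha)$. Framed quivers are included, by adding a vertex of dimension one.

\begin{definition}
We write $\nu\to\nu'$, and call this a \emph{step}, if $\nu-\nu'$ is a positive integer multiple of a positive root and $(\nu,\nu)=(\nu',\nu')$. The \emph{size} of the step is $2\max\{0,p(\nu-\nu')\}$. A \emph{chain} is a sequence of steps $\nu=\nu_0\to\cdots\to\nu_r=\nu'$ with $r\geq0$, and its size is the sum of the sizes of its steps. Let $d(\nu,\nu')$ be the largest size of a chain from $\nu$ to $\nu'$, or $-\infty$ if there is none.
\end{definition}

\begin{theorem}\label{main}
Let $Q$ be any finite quiver, and let $\nu,\nu'\in\mathfrak h$ be such that $\alpha=\nu-\nu'$ is a dimension vector.
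\begin{enumerate}
\item The coproduct of $\nq$ descends to coassociative homomorphisms of filtered algebras
\[
\Delta:A(\nu,\nu')\longrightarrow A(\nu,\nu'')\otimes A(\nu'',\nu'),\qquad\nu''\in\mathfrak h.
\]
\item $A(\nu,\nu')\neq0$ if and only if there is a chain from $\nu$ to $\nu'$.
\item If $A(\nu,\nu')\neq0$, then there is a dimension vector $\alpha^\flat\leq\alpha$ such that
\[
\gr A(\nu,\nu')=\C[\M(\alpha^\flat)],\qquad \dim\M(\alpha^\flat)=d(\nu,\nu').
\]
In particular, $A(\nu,\nu')$ is a Noetherian domain of Gelfand--Kirillov dimension $d(\nu,\nu')$. It is a quantization of $\M(\alpha)$ if and only if $d(\nu,\nu')=\dim\M(\alpha)$.
\item For every chain of maximal size, the iterated coproduct embeds $A(\nu,\nu')$ into $\bigotimes_jA(\nu_{j-1},\nu_j)$.
\end{enumerate}
\end{theorem}

Here $\M(\alpha^\flat)$ is a closed normal subvariety of $\M(\alpha)$, and $\alpha^\flat$ is computed by a finite sequence of reflections (Proposition~\ref{prop:reflection}). Chains are the sequences in the theorem of Kac and Kazhdan \cite{KK}, which gives the following.

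\begin{corollary}\label{cor:KK}
Suppose that $Q$ has no loops. Let $\mathfrak g$ be its Kac--Moody algebra, and let $\mathfrak h$ be the dual of the Cartan subalgebra. Then $A(\Lambda+\rho,\Lambda'+\rho)\neq0$ if and only if the simple $\mathfrak g$-module of highest weight $\Lambda'$ is a subquotient of the Verma module of highest weight $\Lambda$.
\end{corollary}

Theorem~\ref{main} is thus a quantum counterpart of Crawley-Boevey's existence and decomposition theorems. It also shows that Holland's theorem can fail completely without flatness: for some $\alpha$, no parameter gives a quantization of $\M(\alpha)$ (Example~\ref{ex:D4}).

Our induction is modelled on that of \cite{CB1,CB2}. At general parameters, our reflection isomorphisms correspond to those of \cite[\S2]{BL} for global sections. The interpretation of a coproduct as a parabolic restriction appears for skein algebras in \cite{Gom}, and coproducts for the framed Jordan quiver are studied in \cite{GRZ}. The new ingredients are the descent of the necklace coproduct to all reductions, and the exact description of a reflection at the finitely many parameter values where it is not an isomorphism.

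\subsection{Organization of the paper}

Section~\ref{sec:background} recalls quiver varieties and quantized necklaces. Section~\ref{sec:coproduct} constructs the coproduct on the algebras $A(\nu,\nu')$. Section~\ref{sec:reflection} lowers the dimension vector by reflections, and Section~\ref{sec:fundamental} treats the dimension vectors that cannot be lowered. Section~\ref{sec:proof} proves the main theorem and gives examples.

\begin{ntt}
The ground field is $\C$. Loops and multiple arrows are allowed. An arrow $e\in\dq$ has source $e_s$, target $e_t$ and reverse $e^*$. We put $\langle e,e^*\rangle=1$ for $e\in Q$, $\langle e,e^*\rangle=-1$ otherwise, and $\langle e,f\rangle=0$ for $f\neq e^*$. The standard dot product on $\C^{Q_0}$ is written $\lambda\cdot\alpha$. For a filtered algebra $A$ with $\gr A$ commutative and finitely generated, $\dim A$ is the Krull dimension of $\gr A$. It equals the Gelfand--Kirillov dimension of $A$, and $\dim0=-\infty$.
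\end{ntt}

\section{Quiver varieties and quantized necklaces}\label{sec:background}

In Section~\ref{sec:classical} we state the classical results that we use. In Section~\ref{sec:quantum} we fix the conventions for their quantization.

\subsection{Roots and quiver varieties}\label{sec:classical}

A vertex $i$ without loops defines the reflection $s_i\nu=\nu-(\nu,\ep_i)\ep_i$ of $\mathfrak h$. Note that for a dimension vector $\alpha$, the inequality $(\alpha,\ep_i)>0$ can hold only at such a vertex. The \emph{fundamental region} consists of the nonzero dimension vectors with connected support such that $(\alpha,\ep_i)\leq0$ for all $i$. The \emph{positive roots} are the dimension vectors obtained by reflections from the fundamental region or from the $\ep_i$ with $i$ loop-free. They have connected support, and $s_i$ permutes the positive roots other than $\ep_i$. We count the Jordan quiver as extended Dynkin, and write $\delta$ for the minimal imaginary root of an extended Dynkin quiver.

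A point of $\Rep_\alpha$ is a family of $\alpha_{e_s}\times\alpha_{e_t}$ matrices $X^e$, $e\in\dq$. Let $Z(\alpha)\subset\Rep_\alpha$ be the subscheme defined by
\[
\sum_{e_s=i}\langle e,e^*\rangle X^eX^{e^*}=0,\qquad i\in Q_0,
\]
and let $\M(\alpha)$ be the reduced variety underlying $Z(\alpha)/\!/G_\alpha$. The ring $\C[\Rep_\alpha]^{G_\alpha}$ is generated by the traces of closed paths \cite{LP}. For $\alpha'\leq\alpha$, extension by zero preserves the traces of paths of positive length, and so gives a closed embedding $\M(\alpha')\subset\M(\alpha)$.

The traces of the above equations sum to zero, so for $\alpha\neq0$ the scheme $Z(\alpha)$ is cut out by $\alpha\cdot\alpha-1$ equations. We call $\alpha$ \emph{flat} if these form a regular sequence.

\begin{theorem}[Crawley-Boevey \cite{CB1,CB2,CB3}]\label{thm:CB}
\leavevmode
\begin{enumerate}
\item The variety $\M(\alpha)$ is irreducible and normal. Its dimension is the maximum of $2\sum_jp(\beta_j)$ over all decompositions $\alpha=\sum_j\beta_j$ into positive roots.
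\item $\alpha$ is flat if and only if $p(\alpha)\geq\sum_jp(\beta_j)$ for all such decompositions. In particular, $\dim\M(\alpha)=2p(\alpha)$ for a flat root $\alpha$.
\item Let $\alpha$ lie in the fundamental region, and replace $Q$ by its support. Then one of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item $\alpha$ is flat and $Z(\alpha)$ is reduced;
\item $Q$ is extended Dynkin and $\alpha=m\delta$ with $m\geq2$;
\item $Q$ consists of two disjoint subquivers joined by one arrow, and $\alpha$ equals $1$ at both ends of this arrow;
\item $Q$ consists of two disjoint subquivers joined by one arrow, and $\alpha$ equals $1$ at one end of it. The other end is an extending vertex of an extended Dynkin subquiver, which is one of the two parts and on which $\alpha=m\delta$ with $m\geq2$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Part (2) is \cite[Theorem 1.1]{CB1}, and part (3) combines Theorems 1.2 and 8.1 of \cite{CB1} at the parameter zero.

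\begin{theorem}[{Gan--Ginzburg \cite[Theorem 1.1 and \S3]{GG}}]\label{thm:GG}
Join a new vertex $\infty$ by one arrow to an extending vertex of an extended Dynkin quiver. Then $\ep_\infty+m\delta$ is flat, and $Z(\ep_\infty+m\delta)$ is reduced.
\end{theorem}

\subsection{The quantum trace and the reduction}\label{sec:quantum}

The Weyl algebra $W_\alpha$ is generated by the matrix entries $X^e_{pq}$, which have filtration degree one, with the relations
\[
[X^e_{pq},X^f_{uv}]=\langle e,f\rangle\,\delta_{pv}\delta_{qu}.
\]
The quantum moment map at $i$ is the matrix with entries
\[
(\hm_i)_{pq}=\frac12\sum_{e_s=i}\langle e,e^*\rangle\sum_r\bigl(X^e_{pr}X^{e^*}_{rq}+X^{e^*}_{rq}X^e_{pr}\bigr).
\]
Commutators with these entries generate the action of $\GL(\alpha_i)$. A matrix $c$ over $W_\alpha$ that transforms under $\GL(\alpha_i)$ as $\hm_i$ does satisfies
\begin{equation}\label{eq:adjoint}
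[(\hm_i)_{pq},c_{uv}]=\delta_{pv}c_{uq}-\delta_{uq}c_{pv}.
\end{equation}
By $W_\alpha(\hm-\lambda)$ we mean the left ideal generated by the entries of all $\hm_i-\lambda_i$. Since $G_\alpha$ is reductive, $A(\nu,\nu')$ is a quotient of $W_\alpha^{G_\alpha}$, and $\gr A(\nu,\nu')$ is a quotient of $\C[Z(\alpha)]^{G_\alpha}$. Since $\sum_i\tr\hm_i=0$, the algebra $A(\nu,\nu')$ vanishes unless
\begin{equation}\label{eq:casimir}
0=\lambda\cdot\alpha=\tfrac12\bigl((\nu,\nu)-(\nu',\nu')\bigr).
\end{equation}

We write $\nq$ for the bialgebra $\nq_{h,\hbar}$ of \cite{CHLZ} at $h=\hbar=1$, which is Schedler's algebra with its parameter equal to $1$. It is spanned by \emph{links}, that is, finite collections of closed paths in $\dq$ whose arrows are totally ordered by height. Interchanging the adjacent heights of a lower arrow $e$ and a higher arrow $f$ changes a link by $\langle e,f\rangle$ times the link obtained by cutting out both arrows and reconnecting. The product stacks links. The coproduct of a link $K$ is
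\begin{equation}\label{eq:coloring}
\Delta(K)=\sum\Bigl(\prod\langle e,e^*\rangle\Bigr)K^1\otimes K^2 .
\end{equation}
The sum runs over all ways to cut some disjoint pairs $(e,e^*)$, with $e$ the lower arrow, and to color the resulting components by $1$ and $2$. For each cut pair, the strand at the source of $e$ must have color $1$, and the strand at the source of $e^*$ must have color $2$. The product runs over the cut pairs, and $K^t$ is the part of color $t$.

Schedler's quantum trace $\Tr_\alpha:\nq\to W_\alpha^{G_\alpha}$ replaces each closed path by the trace of the product of its matrices, and multiplies the entries from left to right in order of increasing height. It is an algebra homomorphism \cite[\S3.4]{Sch}, and it is surjective because traces generate $\gr W_\alpha^{G_\alpha}$.

\section{The coproduct on $A(\nu,\nu')$}\label{sec:coproduct}

In this section we express the necklace coproduct as a projection of Weyl algebras, and compute its effect on the moment map. The main result is Proposition~\ref{prop:coproduct}.

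\subsection{Restriction to diagonal blocks}

Let $\alpha=\beta+\gamma$. Split the indices at each vertex $i$ into a first block of size $\beta_i$ and a second block of size $\gamma_i$. The generators in the diagonal blocks generate $W_\beta\otimes W_\gamma$. Let $V_{12}$ and $V_{21}$ be the spans of the generators in the two off-diagonal blocks. Each of these spaces consists of commuting elements, and it commutes with $W_\beta\otimes W_\gamma$. Normal ordering gives
\[
W_\alpha=(W_\beta\otimes W_\gamma)\oplus(V_{21}W_\alpha+W_\alpha V_{12}).
\]
Let $\varphi$ be the projection onto the first summand. It is a filtered map of $W_\beta\otimes W_\gamma$-bimodules, and it is $G_\beta\times G_\gamma$-equivariant.

Give $V_{12}$ weight $1$, $V_{21}$ weight $-1$, and the other generators weight $0$. If $v$ has weight zero, then $v-\varphi(v)\in W_\alpha V_{12}$, and hence
\begin{equation}\label{eq:mult}
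\varphi(uv)=\varphi(u)\varphi(v)\qquad\text{for all }u\in W_\alpha.
\end{equation}
Invariant elements have weight zero. Thus $\varphi$ restricts to a homomorphism $W_\alpha^{G_\alpha}\to W_\beta^{G_\beta}\otimes W_\gamma^{G_\gamma}$.

\begin{lemma}\label{lem:wick}
We have $\varphi\circ\Tr_\alpha=(\Tr_\beta\otimes\Tr_\gamma)\circ\Delta$.
\end{lemma}

\begin{proof}
Expand $\Tr_\alpha(K)$ as a sum over matrix indices, and color each index by its block. By Wick's formula, $\varphi$ sends a product of generators to a sum over the perfect matchings of its off-diagonal factors in which each factor from $V_{12}$ is matched with a factor from $V_{21}$ to its right. Each matched pair is replaced by its commutator. A nonzero commutator matches an arrow $e$ with a higher copy of $e^*$, whose source indices have colors $1$ and $2$ respectively. It contributes $\langle e,e^*\rangle$ and identifies the indices just as cutting the pair does. These are the terms of \eqref{eq:coloring}.
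\end{proof}

\subsection{The shift of the parameter}

\begin{lemma}\label{lem:shift}
Let $u$ be a $\GL(\alpha_i)$-invariant element of $W_\alpha(\hm_i-\lambda_i)$. Then $\varphi(u)$ lies in the left ideal of $W_\beta\otimes W_\gamma$ generated by the entries of
\[
\hm^\beta_i-\bigl(\lambda_i+\tfrac12(\gamma,\ep_i)\bigr)
\quad\text{and}\quad
\hm^\gamma_i-\bigl(\lambda_i-\tfrac12(\beta,\ep_i)\bigr),
\]
where $\hm^\beta$ and $\hm^\gamma$ are the moment maps of the two factors.
\end{lemma}

\begin{proof}
Write $\hm_{pq}$ for $(\hm_i)_{pq}$. By averaging, $u=\sum_{p,q}c_{qp}(\hm_{pq}-\lambda_i\delta_{pq})$ for a matrix $c$ satisfying \eqref{eq:adjoint}. We apply $\varphi$ to the four blocks of this sum.

If $p$ is in the first block and $q$ in the second, then $\hm_{pq}\in W_\alpha V_{12}$, and the term is killed. If $p$ is in the second block and $q$ in the first, then $\hm_{pq}\in V_{21}W_\alpha$. Hence
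\[
\varphi(c_{qp}\hm_{pq})=-\varphi([\hm_{pq},c_{qp}])=\varphi(c_{pp})-\varphi(c_{qq}).
\]
Summed over this block, each $\varphi(c_{qq})$ from the first block has coefficient $-\gamma_i$, and each $\varphi(c_{pp})$ from the second block has coefficient $\beta_i$.

For the diagonal blocks we use \eqref{eq:mult}. The symmetric ordering gives
\[
\varphi(\hm_{pq})=\hm^\beta_{pq}+\frac{\delta_{pq}}2\sum_{e_s=i}\gamma_{e_t}
\qquad\text{and}\qquad
\varphi(\hm_{pq})=\hm^\gamma_{pq}-\frac{\delta_{pq}}2\sum_{e_s=i}\beta_{e_t}
\]
in the first and second block respectively. Add up the contributions, and use the identity $(\gamma,\ep_i)=2\gamma_i-\sum_{e_s=i}\gamma_{e_t}$ and its analogue for $\beta$.
\end{proof}

\begin{proposition}\label{prop:coproduct}
The coproduct of $\nq$ descends to coassociative filtered homomorphisms $A(\nu,\nu')\to A(\nu,\nu'')\otimes A(\nu'',\nu')$. For any weights $\nu_0,\dots,\nu_r$, the algebra $\bigotimes_j\gr A(\nu_{j-1},\nu_j)$ is a finite module over $\gr A(\nu_0,\nu_r)$. In particular,
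\begin{equation}\label{eq:superadd}
\dim A(\nu_0,\nu_r)\geq\sum_j\dim A(\nu_{j-1},\nu_j).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\beta=\nu-\nu''$ and $\gamma=\nu''-\nu'$ are dimension vectors. By \eqref{eq:weights}, the two shifted parameters in Lemma~\ref{lem:shift} are those of $(\nu,\nu'')$ and $(\nu'',\nu')$. An invariant element of $W_\alpha(\hm-\lambda)$ is a sum of invariant elements of the left ideals $W_\alpha(\hm_i-\lambda_i)$. Hence $\varphi$ descends to the reductions. By Lemma~\ref{lem:wick} the resulting maps are induced by $\Delta$, and so they are coassociative.

On associated graded algebras, the iterated map restricts invariant functions to block diagonal representations. If the traces of all closed paths of positive length vanish on a direct sum, then the sum is nilpotent, and so is each summand. Thus these traces generate an ideal of finite codimension in the target. Finiteness follows from the graded Nakayama lemma.
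\end{proof}

\section{Reflections}\label{sec:reflection}

We now study the reduction at a single vertex without loops. In Section~\ref{sec:onevertex} we present it as a quotient of an enveloping algebra. In Section~\ref{sec:capelli} we prove the identity which determines this quotient. The consequence for $A(\nu,\nu')$ is Proposition~\ref{prop:reflection}.

\subsection{Reduction at one vertex}\label{sec:onevertex}

Fix $w\geq0$. For $n\geq0$, let $W$ be the Weyl algebra generated by the entries of an $n\times w$ matrix $X$ and a $w\times n$ matrix $Y$, with $[X_{pr},Y_{sq}]=\delta_{pq}\delta_{rs}$. Put
\[
\hm_{pq}=\sum_tX_{pt}Y_{tq}-\frac w2\delta_{pq},\qquad
E_{rs}=\sum_pY_{rp}X_{ps}+\frac n2\delta_{rs}.
\]
For a scalar $\lambda$, let $H(n,\lambda)=(W/W(\hm-\lambda))^{\GL(n)}$. Put $H(n,\lambda)=0$ for $n<0$. The elements $E_{rs}$ satisfy the relations of $\gl_w$. By the first fundamental theorem of invariant theory, $H(n,\lambda)$ is a quotient of $U(\gl_w)$, and it has the quotient filtration, with $E_{rs}$ in degree two.

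\begin{lemma}\label{lem:quadratic}
In $H(n,\lambda)$ we have
\begin{equation}\label{eq:quadratic}
\tr E=n\lambda,\qquad \Bigl(E-\frac n2\Bigr)\Bigl(E-\lambda-\frac{w-n}2\Bigr)=0 .
\end{equation}
These relations are unchanged when $(n,\lambda,E)$ is replaced by $(w-n,-\lambda,E-\lambda)$.
\end{lemma}

\begin{proof}
The first relation follows from $\tr E=\tr\hm$. Since $[\hm_{pq},X_{qs}]=-X_{ps}$, we have, modulo $W(\hm-\lambda)$,
\[
(YXYX)_{rs}=\sum_{p,q}Y_{rp}\Bigl(\hm_{pq}+\frac w2\delta_{pq}\Bigr)X_{qs}
\equiv\Bigl(\lambda-n+\frac w2\Bigr)(YX)_{rs}.
\]
This is the second relation. The last assertion is checked by substitution.
\end{proof}

For $0\leq r\leq w/2$, let $D_r\in U(\gl_w)$ be the $r\times r$ minor in the upper right corner of $E$, with $D_0=1$. The entries involved in these minors commute with each other and lie off the diagonal. So the $D_r$ commute, and they are unchanged when a scalar is added to $E$. They are highest weight vectors for the adjoint action. We call their products, including $1$, the \emph{corner monomials}. Relations of the type \eqref{eq:quadratic}, together with minors, are familiar from the annihilators of generalized Verma modules \cite{Osh}.

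\begin{lemma}\label{lem:monomials}
A two-sided ideal of $U(\gl_w)$ containing the relations \eqref{eq:quadratic} is generated by these relations and the corner monomials that it contains.
\end{lemma}

\begin{proof}
Let $\overline U$ be the quotient of $U(\gl_w)$ by \eqref{eq:quadratic}. Then $\gr\overline U$ is a quotient of $B=S(\gl_w)/(\tr E,E^2)$. Put $V=\C^w$. The part of $B$ of polynomial degree $k$ is obtained from $V^{\otimes k}\otimes(V^*)^{\otimes k}$ by dividing out all insertions of the invariant tensor, and then taking coinvariants for the diagonal action of $S_k$.

By the decomposition of traceless tensors \cite{Koi}, the first quotient is the sum of the modules $V_{\kappa,\kappa'}\otimes S^\kappa\otimes S^{\kappa'}$. Here $\kappa,\kappa'$ are partitions of $k$ with $\ell(\kappa)+\ell(\kappa')\leq w$, the module $V_{\kappa,\kappa'}$ is irreducible of highest weight $(\kappa_1,\kappa_2,\dots,-\kappa'_2,-\kappa'_1)$, and $S^\kappa$ is a Specht module. Hence $B$ is the sum of the $V_{\kappa,\kappa}$ with $2\ell(\kappa)\leq w$, each occurring once.

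The product of the $D_r$ over the column lengths $r$ of $\kappa$ has the highest weight of $V_{\kappa,\kappa}$. It is nonzero in $B$, as one sees by evaluating it on matrices supported in the corner block. Therefore $\overline U$ is the sum of the pairwise non-isomorphic irreducible modules generated by its nonzero corner monomials. An ideal of $\overline U$ is the sum of some of them.
\end{proof}

\begin{lemma}\label{lem:survive}
In $H(n,\lambda)$ we have $D_r=0$ for $r>n$. If $0\leq n\leq w$, then all monomials in the $D_r$ with $r\leq\min\{n,w-n\}$ are nonzero.
\end{lemma}

\begin{proof}
The matrix defining $D_r$ is a product of an $r\times n$ and an $n\times r$ matrix, all of whose entries commute. This gives the first assertion.

For the second, let $X_{pr}$ act as $\partial/\partial Y_{rp}$. Let $Y_1$ consist of the first $n$ rows of $Y$ and $Y_2$ of the other rows, and put $T=Y_2Y_1^{-1}$. In the $W$-module $(\det Y_1)^{\lambda-w/2}\,\C[Y][(\det Y_1)^{-1}]$, the common kernel of the entries of $\hm-\lambda$ is $(\det Y_1)^{\lambda-w/2}\,\C[T]$. So $H(n,\lambda)$ acts on this space. For $r\leq n<s$, the element $E_{rs}$ acts as the derivative with respect to the entry of $T$ in the row $s$ and the column $r$. The monomials in question therefore act as nonzero differential operators with constant coefficients.
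\end{proof}

\subsection{An identity of Capelli type}\label{sec:capelli}

The following computation uses exterior variables, as is usual for Capelli identities (see \cite{IU}).

\begin{lemma}\label{lem:capelli}
Suppose that $0\leq r\leq w/2$ and $r>w-n$. Then in $H(n,\lambda)$,
\[
\prod_{j=0}^{w-2r}\Bigl(\lambda+\frac w2-r-j\Bigr)\cdot D_r=0.
\]
Thus $D_r=0$ unless $\lambda\in\frac w2+\Z$ and $|\lambda|\leq\frac w2-r$.
\end{lemma}

\begin{proof}
Tensor $W$ with the exterior algebra on $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n$, and put
\[
x_t=\sum_p\xi_pX_{pt},\qquad y_t=\sum_q\eta_qY_{tq},\qquad
\tau=\sum_p\xi_p\eta_p,\qquad \Omega=\sum_{p,q}\xi_p\eta_q\hm_{pq}.
\]
The element $\tau$ is central. The $x_t$ anticommute and square to zero, so do the $y_t$, and $x_ty_u+y_ux_t=\delta_{tu}\tau$. Hence the elements $N_t=x_ty_t$ commute with each other, and
\[
N_t^2=\tau N_t,\qquad y_tN_t=\tau y_t,\qquad x_tN_t=0,\qquad
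\Omega=\sum_tN_t-\frac w2\tau .
\]
Let $\Pi=y_1\cdots y_r\,x_{w-r+1}\cdots x_w$, and let $N=\sum_{r<t\leq w-r}N_t$. These formulas give
\[
\Pi\,\Omega=\Pi\Bigl(N+\bigl(r-\tfrac w2\bigr)\tau\Bigr).
\]
Moreover, $\prod_{j=0}^{w-2r}(N-j\tau)=0$. Indeed, it suffices to check this in the commutative ring with generators $\tau,N_t$ and relations $N_t^2=\tau N_t$. That ring is free over $\C[\tau]$, and after inverting $\tau$, the element $N/\tau$ is a sum of $w-2r$ idempotents. Since $N$ commutes with $\Omega$, we obtain
\[
\Pi\prod_{j=0}^{w-2r}\Bigl(\Omega+\bigl(\tfrac w2-r-j\bigr)\tau\Bigr)=0 .
\]
Modulo the left ideal generated by the entries of $\hm-\lambda$, the rightmost $\Omega$ may be replaced by $\lambda\tau$. As $\tau$ is central, we can repeat this for all factors. It follows that the scalar in the statement annihilates $\Pi\,\tau^{w-2r+1}$ modulo this left ideal.

The hypothesis $r>w-n$ says that $w-2r+1\leq n-r$. So the same scalar annihilates $\Pi\,\tau^{n-r}$. By the Cauchy--Binet formula, this element is $\pm(n-r)!\,D_r$ times the top exterior form.
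\end{proof}

\begin{proposition}\label{prop:onevertex}
Suppose that $k=2n-w>0$, and put $a=\lambda+k/2$.
\begin{enumerate}
\item The assignment $E\mapsto E+\lambda$ defines a surjection $H(n,\lambda)\to H(w-n,-\lambda)$.
\item If $a\notin\{1,\dots,k-1\}$, then this map is an isomorphism.
\item If $a\in\{1,\dots,k-1\}$, then $E\mapsto E+a/2$ defines an isomorphism $H(n,\lambda)\to H(n-a,\lambda-a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume that $n\leq w$. After the shift of $E$, both algebras satisfy \eqref{eq:quadratic}. By Lemma~\ref{lem:survive}, a corner monomial vanishes in the target exactly when it has a factor $D_r$ with $r>w-n$. By the same lemma, a monomial with no such factor is nonzero in the source. Now apply Lemma~\ref{lem:monomials}.

(2) Let $r>w-n$. Then $\frac w2-r\leq\frac k2-1$. If $D_r\neq0$ in the source, Lemma~\ref{lem:capelli} shows that $\lambda\in\frac w2+\Z$ and $|\lambda|\leq\frac k2-1$, that is, $a\in\{1,\dots,k-1\}$. So all these $D_r$ vanish. If $n>w$, this includes $D_0=1$, and both algebras are zero. If $n\leq w$, the same corner monomials vanish in both algebras, and Lemma~\ref{lem:monomials} applies.

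(3) The integer $r_0=\frac w2-|\lambda|$ satisfies $r_0>w-n$. By Lemma~\ref{lem:capelli}, $D_r=0$ in the source for all $r>r_0$. If $a>n$, then $\lambda>\frac w2$ and $r_0<0$, so both algebras are zero.

Suppose that $a\leq n$. Regard $W$ as the Weyl algebra of a single arrow joining a vertex $i$ of dimension $n$ to a vertex of dimension $w$, and apply Section~\ref{sec:coproduct} with $\beta=a\ep_i$. Here $W_\beta=\C$, and $\GL(n)$-invariants have weight zero. The two shifted parameters of Lemma~\ref{lem:shift} are
\[
\lambda+(n-a)-\frac w2=0\qquad\text{and}\qquad\lambda-a.
\]
Also $\varphi(E)=E+a/2$, by the symmetric ordering. Hence the stated map is a well-defined surjection. If $r_0<0$, its source is zero. Otherwise $n-a=\frac w2-\lambda$ lies between $0$ and $w$, and $\min\{n-a,w-n+a\}=r_0$. By Lemma~\ref{lem:survive}, all monomials in $D_0,\dots,D_{r_0}$ are nonzero in the target. So the map is injective by Lemma~\ref{lem:monomials}.
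\end{proof}

\subsection{The reflection isomorphisms}

\begin{proposition}\label{prop:reflection}
Let $\alpha=\nu-\nu'$ be a dimension vector with $(\alpha,\ep_i)>0$. There is a filtered surjection $A(\nu,\nu')\to A(s_i\nu,s_i\nu')$, and an isomorphism of filtered algebras
\[
A(\nu,\nu')\cong
\begin{cases}
A(s_i\nu,\nu'),&\text{if $(\nu,\ep_i)\in\Z$ and $(\nu,\ep_i)>0>(\nu',\ep_i)$},\\
A(s_i\nu,s_i\nu'),&\text{otherwise}.
\end{cases}
\]
On associated graded algebras, these maps send the trace of each closed path of positive length to the trace of the same path.
\end{proposition}

\begin{proof}
Put $n=\alpha_i$ and $w=\sum_{e_s=i}\alpha_{e_t}$. Assemble the matrices $X^e$ with $e_s=i$ into an $n\times w$ matrix $X$, and the matrices $\langle e,e^*\rangle X^{e^*}$ into a $w\times n$ matrix $Y$. Then $W_\alpha=W^\circ\otimes W$, where $W^\circ$ is generated by the arrows not meeting $i$, and $\hm_i$ is the matrix $\hm$ of Section~\ref{sec:onevertex}. For $j\neq i$,
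\[
\hm_j=\hm_j^\circ-\sum_{e_s=i,\ e_t=j}E^{(e)},
\]
where $\hm^\circ_j$ has entries in $W^\circ$ and $E^{(e)}$ is the diagonal block of $E$ indexed by $e$. Taking $\GL(n)$-invariants first shows that $A(\nu,\nu')$, with its filtration, is the reduction of $W^\circ\otimes H(n,\lambda_i)$ by $\prod_{j\neq i}\GL(\alpha_j)$ at the parameters $\lambda_j$.

There are $-(\ep_i,\ep_j)$ terms in the last sum. So the substitution $E\mapsto E+c$ replaces $\lambda_j$ by $\lambda_j-c\,(\ep_i,\ep_j)$. In Proposition~\ref{prop:onevertex} we have $k=(\alpha,\ep_i)$, $a=(\nu,\ep_i)$ and $a-k=(\nu',\ep_i)$. For $c=\lambda_i$, the new dimension vector and parameter are those of $(s_i\nu,s_i\nu')$. For $c=a/2$, they are those of $(s_i\nu,\nu')$. This gives the maps.

The trace of a closed path of positive length is a polynomial in the entries of $YX$ and of the arrows not meeting $i$. The maps fix the symbols of all these entries.
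\end{proof}

We call the first case of the proposition \emph{exceptional}. In that case $\nu\to s_i\nu$ is a step of size zero, and the isomorphism is the coproduct, followed by the identification $A(\nu,s_i\nu)=\C$.

\section{The fundamental region}\label{sec:fundamental}

This section treats the dimension vectors to which Proposition~\ref{prop:reflection} does not apply. Only the multiples of $\delta$ fail to be flat, and for them we use the coproduct.

\begin{lemma}\label{lem:flat}
Let $\alpha\neq0$ have connected support, with $(\alpha,\ep_i)\leq0$ whenever $\alpha_i\geq2$. Suppose that $\alpha$ is not of the form $m\delta$, $m\geq2$, on an extended Dynkin support. Then $\alpha$ is flat and $Z(\alpha)$ is reduced.
\end{lemma}

\begin{proof}
Replace $Q$ by the support, and use induction on the number of arrows. Call a vertex $j$ a \emph{node} if $\alpha_j=1$ and $Q$ is a union of two connected subquivers, each with at least one arrow, which have only the vertex $j$ in common.

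Suppose that there is a node $j$. The restrictions $\alpha^1,\alpha^2$ of $\alpha$ to the two subquivers satisfy the hypotheses. In each of the three quivers, the equation at $j$ follows from the other equations by taking traces. Hence $Z(\alpha)=Z(\alpha^1)\times Z(\alpha^2)$ as schemes, and the numbers of equations add up. The claim follows by induction.

Suppose that there is no node. If $(\alpha,\ep_j)>0$ for some $j$, then $\alpha_j=1$, and $j$ is either isolated or a leaf attached to a vertex of dimension one. So $Z(\alpha)$ is a point or the curve $xy=0$. Otherwise $\alpha$ lies in the fundamental region, and we apply Theorem~\ref{thm:CB}(3). Case (a) is the claim, and case (b) is excluded. In case (c), the absence of nodes forces $Q$ to be a single arrow, which we have treated. In case (d), it forces the first part to be a single vertex without loops, and Theorem~\ref{thm:GG} applies.
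\end{proof}

\begin{proposition}\label{prop:fundamental}
Suppose that $\alpha=\nu-\nu'$ lies in the fundamental region and $(\nu,\nu)=(\nu',\nu')$. Then $\gr A(\nu,\nu')=\C[\M(\alpha)]$. Its dimension is $2m$ if $\alpha=m\delta$ on an extended Dynkin support, and $2p(\alpha)$ otherwise.
\end{proposition}

\begin{proof}
Suppose first that Lemma~\ref{lem:flat} applies. We recall Holland's argument \cite{Hol}. By \eqref{eq:casimir}, $\hm-\lambda$ defines a Lie algebra homomorphism from $\mathfrak p=\operatorname{Lie}(G_\alpha/\C^\times)$ to $W_\alpha$. The Chevalley--Eilenberg complex $W_\alpha\otimes\bigwedge\mathfrak p$ is filtered, with $\mathfrak p$ in degree two, and its associated graded complex is the Koszul complex of the equations of $Z(\alpha)$. By flatness, the latter is exact in positive degrees. Hence $\gr\bigl(W_\alpha/W_\alpha(\hm-\lambda)\bigr)=\C[Z(\alpha)]$. Since $Z(\alpha)$ is reduced, taking invariants gives $\C[\M(\alpha)]$. Its dimension is $2p(\alpha)$ by Theorem~\ref{thm:CB}(2). This includes $\alpha=\delta$, where the dimension is $2$.

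Now let $\alpha=m\delta$ with $m\geq2$. Then $(\nu,\delta)=0$, so all the weights $\nu-j\delta$ have the same norm. By the first case and \eqref{eq:superadd}, $\dim A(\nu,\nu')\geq2m$. Let $\widetilde\alpha=\ep_\infty+m\delta$ be as in Theorem~\ref{thm:GG}. It lies in the fundamental region of the enlarged quiver and has $p(\widetilde\alpha)=m$. So $\C[Z(\widetilde\alpha)]^{G_{\widetilde\alpha}}$ is a domain of dimension $2m$. Setting the two new matrices equal to zero gives surjections
\[
\C[Z(\widetilde\alpha)]^{G_{\widetilde\alpha}}\longrightarrow\C[Z(\alpha)]^{G_\alpha}\longrightarrow\gr A(\nu,\nu').
\]
A proper quotient of this domain has smaller dimension. Hence both maps are isomorphisms.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Two lemmas on chains remain to be proved. The first gives a lower bound for the dimension of $A(\nu,\nu')$, and the second transports chains through a reflection.

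\begin{lemma}\label{lem:lower}
For all weights $\nu,\nu'$ we have $\dim A(\nu,\nu')\geq d(\nu,\nu')$.
\end{lemma}

\begin{proof}
By \eqref{eq:superadd}, it suffices to show that for a step $\nu\to\nu'$, the dimension of $A(\nu,\nu')$ is at least the size of the step. We use induction on the sum of the coordinates of $\alpha=\nu-\nu'$. If $\alpha$ lies in the fundamental region, the claim follows from Proposition~\ref{prop:fundamental}, since $p(m\delta)=1$. Otherwise $(\alpha,\ep_i)>0$ for some $i$. If $\alpha$ is a multiple of $\ep_i$, then $W_\alpha=\C$ and $\lambda_i=0$ by \eqref{eq:casimir}, so $A(\nu,\nu')=\C$ and the size is zero. If not, $s_i\nu\to s_i\nu'$ is a step of the same size with smaller dimension vector. By Proposition~\ref{prop:reflection}, $A(s_i\nu,s_i\nu')$ is a quotient of $A(\nu,\nu')$, and the claim follows by induction.
\end{proof}

\begin{lemma}\label{lem:fold}
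Let $i$ be a vertex without loops. Unless $(\nu,\ep_i)$ and $(\nu',\ep_i)$ are nonzero integers of opposite signs, we have $d(\nu,\nu')\geq d(s_i\nu,s_i\nu')$.
\end{lemma}

\begin{proof}
Take a chain from $s_i\nu$ to $s_i\nu'$. Call a step $\kappa\to\kappa'$ \emph{vertical} if $\kappa-\kappa'$ is a multiple of $\ep_i$. Then $(\kappa,\ep_i)$ is a positive integer, $\kappa'=s_i\kappa$, and the size is zero. The reflection $s_i$ takes every other step to a step of the same size. The numbers $(\kappa,\ep_i)$ along the chain are congruent modulo $\Z$. If they are not integers, there are no vertical steps, and we apply $s_i$ to the chain.

Suppose that they are integers. For a weight $\kappa$ of the chain, write $\{\kappa,s_i\kappa\}=\{\kappa^+,\kappa^-\}$ with $(\kappa^+,\ep_i)\geq0\geq(\kappa^-,\ep_i)$. Either $\kappa^+=\kappa^-$, or $\kappa^+\to\kappa^-$ is a vertical step. We claim that a step $\kappa\to\kappa'$ gives chains of the same size from $\kappa^+$ to $\kappa'^+$ and from $\kappa^-$ to $\kappa'^-$.

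For a vertical step, take the empty chains. For any other step, consider it together with its image under $s_i$. One of these two steps ends at $\kappa'^+$; if it does not start at $\kappa^+$, precede it by $\kappa^+\to\kappa^-$. One of them starts at $\kappa^-$; if it does not end at $\kappa'^-$, follow it by $\kappa'^+\to\kappa'^-$. This proves the claim.

By hypothesis, $(\nu,\nu')$ is either $((s_i\nu)^+,(s_i\nu')^+)$ or $((s_i\nu)^-,(s_i\nu')^-)$. Concatenating the corresponding chains proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) is Proposition~\ref{prop:coproduct}. We prove the following by induction on the sum of the coordinates of $\alpha$: if $A(\nu,\nu')\neq0$, then
\begin{equation}\label{eq:claim}
\gr A(\nu,\nu')=\C[\M(\alpha^\flat)]\quad\text{and}\quad\dim A(\nu,\nu')\leq d(\nu,\nu')
\end{equation}
for some $\alpha^\flat\leq\alpha$ with $(\alpha^\flat,\ep_i)\leq0$ for all $i$. Here the equality identifies the traces of closed paths of positive length.

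Suppose first that $(\alpha,\ep_i)\leq0$ for all $i$. Write $\alpha=\alpha^1+\dots+\alpha^r$ according to the connected components of its support, and put $\nu_j=\nu-\alpha^1-\dots-\alpha^j$. Each $\alpha^j$ lies in the fundamental region and is orthogonal to all vectors supported on the other components. Therefore $A(\nu,\nu')=\bigotimes_jA(\nu_{j-1},\nu_j)$. Each factor is nonzero, so all $\nu_j$ have the same norm by \eqref{eq:casimir}. Proposition~\ref{prop:fundamental} gives the equality in \eqref{eq:claim} with $\alpha^\flat=\alpha$. It also shows that the chain $\nu_0\to\cdots\to\nu_r$ has size $\dim A(\nu,\nu')$, once each step with difference $m\delta$ is divided into $m$ steps with difference $\delta$.

Suppose next that $(\alpha,\ep_i)>0$ for some $i$. Proposition~\ref{prop:reflection} identifies $A(\nu,\nu')$ with $A(s_i\nu,\nu')$ or with $A(s_i\nu,s_i\nu')$. The new dimension vector is smaller, so \eqref{eq:claim} holds for the new pair. In the exceptional case, $d(\nu,\nu')\geq d(s_i\nu,\nu')$ because $\nu\to s_i\nu$ is a step. In the other case, $d(\nu,\nu')\geq d(s_i\nu,s_i\nu')$ by Lemma~\ref{lem:fold}, since $(\nu,\ep_i)-(\nu',\ep_i)>0$. This completes the induction.

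Together with Lemma~\ref{lem:lower}, we obtain $\dim A(\nu,\nu')=d(\nu,\nu')$ in all cases. This proves (2) and the two formulas in (3). The remaining assertions of (3) hold because $\M(\alpha^\flat)\subset\M(\alpha)$ are irreducible varieties.

For (4), take a chain of size $d=d(\nu,\nu')$. The algebra $\bigotimes_j\gr A(\nu_{j-1},\nu_j)$ has dimension at least $d$ by Lemma~\ref{lem:lower}, and it is finite over the image of $\gr A(\nu,\nu')$ by Proposition~\ref{prop:coproduct}. Since $\gr A(\nu,\nu')$ is a domain of dimension $d$, the associated graded map of the iterated coproduct is injective. Hence so is the map itself.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KK}]
The roots of $Q$ are those of $\mathfrak g$. By \cite[Theorem 2]{KK}, the simple module of highest weight $\Lambda'$ occurs in the Verma module of highest weight $\Lambda$ if and only if $\Lambda-\Lambda'=\sum_jn_j\beta_j$ for positive roots $\beta_j$ and positive integers $n_j$ such that
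\[
2\Bigl(\Lambda+\rho-\sum_{l<j}n_l\beta_l,\ \beta_j\Bigr)=n_j(\beta_j,\beta_j)\qquad\text{for all }j.
\]
These equations say that the weights $\Lambda+\rho-\sum_{l\leq j}n_l\beta_l$ form a chain.
\end{proof}

We close with three examples. The last one has no counterpart in the flat case.

\begin{example}
Let $Q$ be a Dynkin quiver. All steps have size zero, so every $A(\nu,\nu')$ is $\C$ or $0$. If $\nu$ is dominant, regular and integral, and $x,y$ lie in the Weyl group, then $A(x\nu,y\nu)=\C$ exactly when $x\leq y$ in the Bruhat order.
\end{example}

\begin{example}
Let $Q$ be extended Dynkin and $m\geq1$. The algebra $A(\nu,\nu-m\delta)$ is nonzero exactly when $(\nu,\delta)=0$. When $Q$ has no loops, this says that $\nu-\rho$ has critical level. The algebra then quantizes $\M(m\delta)$, and the coproduct embeds it into $A(\nu,\nu-\delta)^{\otimes m}$. For the Jordan quiver, this is an embedding into the $m$-th Weyl algebra, as in \cite{LS}.
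\end{example}

\begin{example}\label{ex:D4}
Let $Q$ be of type $\widetilde D_4$. Let $\alpha$ equal $3$ at the central vertex and $(n_1,\dots,n_4)=(3,3,3,7)$ at the leaves. Then $\M(\alpha)$ contains the surface $\M(\delta)$. We claim that $A(\nu,\nu')$ is $\C$ or $0$ for every parameter.

Otherwise $\alpha^\flat=\delta=(2;1,1,1,1)$, in whatever order Proposition~\ref{prop:reflection} is applied. Apply it at the leaves for as long as possible; each leaf must end with dimension $1$. The first move at the leaf $j$ must be exceptional, since the other move gives the dimension $3-n_j\leq0$. So the numbers $a=(\nu,\ep_j)$ and $b=(\nu',\ep_j)$ satisfy $|a|+|b|=2n_j-3$. Moves at the leaves change only their signs, and at the end $a-b=-1$. Thus $a$ and $b$ end with the same sign, and $\lambda_j=\pm(n_j-\frac32)$.

The dimension vector is now $(3;1,1,1,1)$. The move at the central vertex must also be exceptional, which forces the parameter there to be zero. Then \eqref{eq:casimir} reads $\pm\frac32\pm\frac32\pm\frac32\pm\frac{11}2=0$, which is impossible.
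\end{example}

\begin{remark}[Traces and singular vectors]
Our proof of Corollary~\ref{cor:KK} shows that two objects obey the same numerical criterion; it does not construct a map between them. The coproduct lets one compose a trace on $A(\nu,\nu'')$ with a trace on $A(\nu'',\nu')$, just as one composes homomorphisms of Verma modules. We do not know whether these traces correspond naturally to singular vectors.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} R. Bezrukavnikov and I. Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. 223 (2021), 1097--1226.

\bibitem{BLB} R. Bocklandt and L. Le Bruyn, \emph{Necklace Lie algebras and noncommutative symplectic geometry}, Math. Z. 240 (2002), 141--167.

\bibitem{CHLZ} X. Chen, M. Huang, M. Liu and J. Zhang, \emph{Biquantization of the necklace Lie bialgebra}, arXiv:2604.02853.

\bibitem{CB1} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001), 257--293.

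\bibitem{CB2} W. Crawley-Boevey, \emph{Decomposition of Marsden--Weinstein reductions for representations of quivers}, Compositio Math. 130 (2002), 225--239.

\bibitem{CB3} W. Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. 325 (2003), 55--79.

\bibitem{GRZ} D. Gaiotto, M. Rap\v{c}\'ak and Y. Zhou, \emph{Deformed double current algebras, matrix extended $\mathcal W_\infty$ algebras, coproducts, and intertwiners from the M2-M5 intersection}, arXiv:2309.16929.

\bibitem{GG} W. L. Gan and V. Ginzburg, \emph{Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras}, Int. Math. Res. Pap. (2006), Art. ID 26439.

\bibitem{Gin} V. Ginzburg, \emph{Non-commutative symplectic geometry, quiver varieties, and operads}, Math. Res. Lett. 8 (2001), 377--400.

\bibitem{Gom} J. R. G\'omez Garc\'ia, \emph{HOMFLY parabolic restriction, defect skein theory and the Turaev coproduct}, arXiv:2601.03196.

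\bibitem{Hol} M. P. Holland, \emph{Quantization of the Marsden--Weinstein reduction for extended Dynkin quivers}, Ann. Sci. \'Ecole Norm. Sup. (4) 32 (1999), 813--834.

\bibitem{IU} M. Itoh and T. Umeda, \emph{On central elements in the universal enveloping algebras of the orthogonal Lie algebras}, Compositio Math. 127 (2001), 333--359.

\bibitem{KK} V. G. Kac and D. A. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979), 97--108.

\bibitem{Koi} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989), 57--86.

\bibitem{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. 317 (1990), 585--598.

\bibitem{LS} T. Levasseur and J. T. Stafford, \emph{The kernel of an homomorphism of Harish-Chandra}, Ann. Sci. \'Ecole Norm. Sup. (4) 29 (1996), 385--397.

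\bibitem{LZZ} M. Liu, J. Zhang and H. Zhao, \emph{Quantization of preprojective algebras and the type A rational Cherednik algebra}, arXiv:2609.15206.

\bibitem{Osh} T. Oshima, \emph{A quantization of conjugacy classes of matrices}, Adv. Math. 196 (2005), 124--146.

\bibitem{Sch} T. Schedler, \emph{A Hopf algebra quantizing a necklace Lie algebra canonically associated to a quiver}, Int. Math. Res. Not. 2005, no. 12, 725--760.

\bibitem{Zhao} H. Zhao, \emph{Commutativity of quantization and reduction for quiver representations}, arXiv:2105.05440.

\end{thebibliography}

\end{document}
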